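\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bH}{\mathbf H}
\newcommand{\bC}{\mathbf C}
\DeclareMathOperator{\Av}{Av}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Minimal mass blow-up for HW]{Uniqueness of minimal mass blow-up solutions for the mass-critical half-wave equation}
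\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite-time blow-up solutions of ground-state mass for the one-dimensional half-wave equation
\[ i\partial_tu=|D|u-|u|^2u. \]
Up to phase and space-time translations, every such solution in $H^{1/2}$ is the Krieger--Lenzmann--Rapha\"el solution with the same energy and momentum. No symmetry, decay, or additional regularity is assumed. This is the half-wave analogue of Merle's theorem for the nonlinear Schr\"odinger equation, and it answers a question of Krieger, Lenzmann, and Rapha\"el.

The main step is to rule out radiation that keeps part of the energy while escaping to infinite frequency. For this we construct an adiabatic invariant of the linearized flow at the $L^2$ level and prove that it is almost monotone after averaging over long time intervals. The only spectral input is the nondegeneracy of the ground state.
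\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the \emph{focusing cubic half-wave equation} on the line,
\begin{equation}\label{eq:HW}
 i\partial_tu=|D|u-|u|^2u,\qquad u(0)=u_0\in H^{1/2}(\R),
\end{equation}
where $|D|$ has symbol $|\xi|$. It is a basic model of mass-critical dynamics with a nonlocal operator; see \cite{KLR} for its physical origins. Its symmetries include translations in space and time, phase rotations, the scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$, and the time reversal $u\mapsto\bar u(-t)$. The flow conserves mass, momentum, and energy:
\begin{gather*}
 M(u)=\int|u|^2,\qquad P(u)=\int-i\bar u\,\partial_xu,\\
 E(u)=\frac12\int||D|^{1/2}u|^2-\frac14\int|u|^4 .
\end{gather*}
Let $Q$ be the even positive ground state of $|D|Q+Q-Q^3=0$, which is unique by the theorem of Frank and Lenzmann \cite{FL}. The sharp Gagliardo--Nirenberg inequality reads
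\begin{equation}\label{eq:sharpGN}
 E(u)\ge\frac12\norm{u}_{\dot H^{1/2}}^2\Big(1-\frac{M(u)}{M(Q)}\Big),
\end{equation}
so blow-up requires $M(u)\ge M(Q)$.

Krieger, Lenzmann, and Rapha\"el \cite{KLR} showed that this bound is attained. For each $E_0>0$ and $P_0\in\R$, they constructed a finite-time blow-up solution with mass $M(Q)$, energy $E_0$, and momentum $P_0$. Several blow-up regimes are now known above the threshold. Cao, Su, and Zhang \cite{CSZ} constructed multi-bubble solutions, and Kim, Kwon, and Park \cite{KKP1} constructed solutions of Bourgain--Wang type. For even data with negative energy and mass slightly above $M(Q)$, Park \cite{Park} proved finite-time blow-up, and Kim, Kwon, and Park \cite{KKP2} proved the log-log upper bound on the rate.

The classification at the threshold itself has remained open. Uniqueness of minimal mass blow-up solutions is the first of the three questions posed in \cite{KLR}, and it is recorded as unsolved in \cite{Lan,KKP1,KKP2}. Variational arguments show that a general minimal mass blow-up solution converges to $Q$ after renormalization (compare \cite{Dinh} for fractional NLS), but they determine neither the solution nor its rate. Our main theorem settles the question.

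\begin{theorem}\label{thm:main}
For each $(E_0,P_0)\in(0,\infty)\times\R$ there is a maximal solution $\cS_{E_0,P_0}\in C((T_-,0);H^{1/2})$ of the half-wave equation, with mass $M(Q)$, energy $E_0$, momentum $P_0$, and blow-up time $0$, such that the following holds.

Let $u_0\in H^{1/2}(\R)$ with $M(u_0)=M(Q)$, and suppose that the solution $u$ of \eqref{eq:HW} blows up at a finite time $T>0$. Then $E(u_0)>0$, and there exist $x_0,\gamma_0\in\R$ such that
\begin{equation}\label{eq:class}
 u(t,x)=e^{i\gamma_0}\,\cS_{E(u_0),P(u_0)}(t-T,x-x_0).
\end{equation}
Moreover, with the universal constant $e_1>0$ defined in \eqref{eq:e12},
\begin{equation}\label{eq:rate}
 \lim_{t\uparrow T}\,(T-t)\norm{u(t)}_{\dot H^{1/2}}=\Big(\frac{2e_1M(Q)}{E(u_0)}\Big)^{1/2}.
\end{equation}
\end{theorem}

The existence statement is due to \cite{KLR}. The new assertion is that there are no other solutions. After scaling, minimal mass blow-up is thus described by the single parameter $P_0/E_0$. The second question in \cite{KLR} asks what these solutions do in the past. The classification gives a partial answer.

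\begin{corollary}\label{cor:past}
A solution with $M(u)=M(Q)$ and $|P(u)|<2E(u)$ cannot blow up in finite time in both directions. In particular, $T_-=-\infty$ if $|P_0|<2E_0$.
\end{corollary}

\begin{remark}[Method and novelties]
We use a localized virial estimate of the type introduced by Rapha\"el and Szeftel \cite{RS} and adapted to \eqref{eq:HW} in \cite{KLR}. Our profile continues the expansion of \cite{KLR} to all orders, using a cancellation like the one exploited in \cite{KKP2} for the almost self-similar profile. The new ingredients are the operator $A$ of Section~\ref{sec:adiabatic} and the averaged monotonicity in Proposition~\ref{prop:norad}. The averaging rests on two classical tools of spectral theory, the virial theorem and the RAGE theorem \cite{ReedSimon}. It allows for internal modes, embedded eigenvalues, and threshold resonances of the linearized operator. In particular, we do not use the computer-assisted spectral property of \cite{Park}, which is stated there for even functions.
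\end{remark}

\begin{remark}[Comparison with other equations]
For the mass-critical NLS, the corresponding theorem is due to Merle \cite{Merle93}, and Dodson \cite{Dodson} extended it to $L^2$. See \cite{MMZ} for the Hartree equation. Both equations are pseudo-conformally invariant. Without this symmetry, uniqueness was proved by Rapha\"el and Szeftel \cite{RS} for an inhomogeneous NLS, and by Martel, Merle, and Rapha\"el \cite{MMR} for the critical gKdV equation. These proofs use the dispersive properties of the flow. In contrast, $e^{-it|D|}$ merely translates the positive and negative frequencies, and \eqref{eq:HW} has traveling waves of arbitrarily small mass \cite{KLR}.
\end{remark}

\subsection{Strategy of the proof}
Let $u$ be a minimal mass blow-up solution with concentration scale $\lambda$, and set $ds/dt=1/\lambda$. After renormalization, $u$ becomes $Q_z+\eps$. Here $z=(b,v)$ consists of a scaling speed and a velocity, and the profile $Q_z$ solves the equation up to $O(|z|^{N+1})$. The conservation laws give
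\[ |z|^2+\norm{\eps}_{H^{1/2}}^2\lesssim\lambda . \]
This allows $\eps$ to carry a fixed part of the energy, or even all of it.

We first use a localized virial identity and the finiteness of $\int\lambda\,ds$ to obtain a Riccati inequality. It shows that $\lambda+|z|\lesssim1/s$, and that the local $H^{1/2}$ norm of $\eps$ is $O(1/s)$ on average.

Next we measure $\eps$ by a quadratic form $(A\eps,\eps)\sim\norm{\eps}_{L^2}^2$ that is conserved by the linearized flow. It equals the linearized energy on all bound states and behaves like a multiple of the mass at high frequencies. For some $\kappa>0$, we obtain
\begin{equation}\label{eq:intro}
 \frac d{ds}\log\frac{(A\eps,\eps)}{\lambda^{1-\kappa}}=\frac{b\,\bH(\eps)+\bC(\eps)}{(A\eps,\eps)}+O(\lambda)
\end{equation}
as long as $\eps$ dominates the profile error. The form $\bH$ is quadratic and $\bC$ is cubic. Both contribute terms of the critical size $1/s$, and we have no pointwise sign for either. On a long time interval, however, $\eps$ is the sum of an almost periodic linear solution and a part that is locally small on average. We deduce that the mean of $\bH$ is asymptotically nonnegative and the mean of $\bC$ is negligible. The ratio on the left of \eqref{eq:intro} therefore cannot decay like a power of $s$. But it is $O(\lambda^\kappa)=O(s^{-\kappa})$. Hence $\eps$ is controlled by the profile error, and $\norm{\eps}_{L^2}\lesssim s^{1-N}$.

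Finally, $N$ is arbitrary, so a backward $L^2$ estimate with a fixed polynomial loss gives uniqueness. That the radiation carries no energy is a consequence of uniqueness and is not needed beforehand.

\begin{remark}[Global solutions]
The assumption $T<\infty$ enters through $\int\lambda\,ds<\infty$. We make no claim about the long-time behavior of global solutions with mass $M(Q)$, nor about $T_-$ when $|P_0|\ge2E_0$.
\end{remark}

\section{Notation and preliminaries}
\underline{\textit{Notation.}} We write $(f,g)=\Re\int f\bar g$, $\norm f=\norm f_{L^2}$, $\norm f_{\dot H^{1/2}}^2=(|D|f,f)$, and $\norm f_{H^{1/2}}^2=\norm f^2+\norm f_{\dot H^{1/2}}^2$. Operators are real-linear, and adjoints refer to $(\cdot,\cdot)$. We set
\[
 \Lambda=\tfrac12+y\partial_y,\quad D_\theta=e^{\theta\Lambda},\quad \Gamma=(\Lambda,\partial_y,-i),\quad \Av_JF=\frac1J\int_0^JF(\sigma)\,d\sigma .
\]
The gradient of the energy is $E'(w)=|D|w-|w|^2w$. We expand $|w+f|^2(w+f)=|w|^2w+V_wf+\cN_w(f)$, where
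\[ V_wf=2|w|^2f+w^2\bar f,\qquad \cN_w(f)=2w|f|^2+\bar wf^2+|f|^2f . \]
Given $C^1$ parameters $(\lambda,\alpha,\gamma)$, the substitution
\begin{equation}\label{eq:renorm}
 u(t,x)=\frac{e^{i\gamma}}{\lambda^{1/2}}\,w\Big(s,\frac{x-\alpha}\lambda\Big),\qquad\frac{ds}{dt}=\frac1\lambda
\end{equation}
turns \eqref{eq:HW} into
\begin{equation}\label{eq:w}
 w_s=-i(E'(w)+w)+p\cdot\Gamma w,\qquad p=\Big(\frac{\lambda_s}\lambda,\frac{\alpha_s}\lambda,\gamma_s-1\Big).
\end{equation}
Note that $M(w)=M(u)$, $E(w)=\lambda E(u)$, and $P(w)=\lambda P(u)$.

\medskip
\underline{\textit{Preliminary estimates.}} We use the Cauchy theory of \cite{KLR}. The problem \eqref{eq:HW} is locally well-posed in $H^{1/2}$, higher regularity persists, $M,P,E$ are conserved, and $\norm{u(t)}_{H^{1/2}}\to\infty$ at a finite endpoint of the lifespan.

The Gagliardo--Nirenberg inequalities give
\begin{equation}\label{eq:GN}
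 \norm{f^2}\lesssim\norm f\norm f_{H^{1/2}},\qquad\norm{f^3}\lesssim\norm f\norm f_{H^{1/2}}^2 .
\end{equation}
Set $\varpi(x)=x\log(e^2/x)$. If $\norm f_{H^{1/2}}\le1$, then
\begin{equation}\label{eq:log}
 \norm{g_1f}\lesssim\norm{g_1}_{H^{1/2}}\varpi(\norm f),\qquad
 \norm{g_1g_2f}\lesssim\norm{g_1}_{H^{1/2}}\norm{g_2}_{H^{1/2}}\varpi(\norm f).
\end{equation}
Indeed, use $\norm{gf}\le\norm g_{L^r}\norm f^{1-4/r}\norm f_{L^4}^{4/r}$ with $r=4\log(e^2/\norm f)$, together with $\norm{g_j}_{L^r}\lesssim\sqrt r\norm{g_j}_{H^{1/2}}$. By \eqref{eq:log} and Osgood's lemma, solutions of \eqref{eq:HW} are unique in $L^\infty_tH^{1/2}$. This is Yudovich's argument; see also \cite{GG}.

\begin{lemma}[Localized scaling]\label{lem:comm}
Let $\chi\in H^\infty(\R)$ be real-valued. For $m\ge1$, set $\chi_m=\chi(\cdot/m)$, $\psi_m(y)=\int_0^y\chi_m^2$, and $\Lambda_m=\psi_m\partial_y+\frac12\chi_m^2$. Then
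\[ ([|D|,\Lambda_m]f,f)=\norm{\chi_mf}_{\dot H^{1/2}}^2+O(m^{-1}\norm f^2). \]
\end{lemma}
\begin{proof}
In Fourier variables, the commutator has kernel
\[ \frac1{2\pi}\widehat{\chi_m^2}(\xi-\xi')\,\frac{(|\xi|-|\xi'|)(\xi+\xi')}{2(\xi-\xi')}. \]
The last factor differs from $\frac12(|\xi|+|\xi'|)$ by at most $\frac12|\xi-\xi'|$. By Young's inequality, the left side equals $(\chi_m^2f,|D|f)+O(m^{-1}\norm f^2)$. To conclude, take $a=\chi_m$ in the bound
\begin{equation}\label{eq:calderon}
 \norm{[|D|,a]}_{L^2\to L^2}\le(2\pi)^{-1}\norm{\widehat{a'}}_{L^1},
\end{equation}
which follows in the same way from $||\xi|-|\xi'||\le|\xi-\xi'|$.
\end{proof}

\underline{\textit{Linearized operator.}} Let $V=V_Q$, $L=|D|+1-V$, and $\cL=-iL$. We write $V'=[\partial_y,V]$, so that $[L,\Lambda]=|D|+yV'$. The operator $L$ acts as $L_+=|D|+1-3Q^2$ on real parts and as $L_-=|D|+1-Q^2$ on imaginary parts. By \cite{FL,KLR}, we have $Q\in H^\infty$, $Q\lesssim\jp y^{-2}$, and
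\[ \ker L_+=\R Q',\qquad L_-\ge0,\qquad\ker L_-=\R Q,\qquad L_+\Lambda Q=-Q . \]
Also $E(Q)=0$ and $\norm Q_{\dot H^{1/2}}^2=M(Q)$.

Let $\cY_k$ be the space of $f$ with $(y\partial_y)^jf\in H^\infty$ for $j\le k$, and let $\cY=\bigcap_k\cY_k$. These spaces are algebras, and they are preserved by $\partial_y$, $|D|$, and $(|D|+1)^{-1}$.

\begin{lemma}\label{lem:Y}
We have $Q\in\cY$. If $f\in L^2$ and $Lf\in\cY$, then $f\in\cY$.
\end{lemma}
\begin{proof}
Interpolating between $\jp y^{5/4}Q\in L^2$ and $Q\in H^\infty$ gives $yQ^2\in H^\infty$. Suppose $Q\in\cY_k$. The top-order term of $(y\partial_y)^{k+1}Q^3$ is $3yQ^2\partial_y(y\partial_y)^kQ\in H^\infty$. Hence $Q=(|D|+1)^{-1}Q^3\in\cY_{k+1}$. The same induction applies to $f=(|D|+1)^{-1}(Lf+Vf)$, which lies in $H^\infty$ by ellipticity.
\end{proof}

Define real functions $R,\rho\in\cY$ (even) and $G\in\cY$ (odd) by $L_-R=\Lambda Q$, $L_+\rho=R$, and $L_-G=-Q'$. Set
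\begin{equation}\label{eq:e12}
 e_1=(R,\Lambda Q)=(L_-R,R)>0,\qquad e_2=-(G,Q')=(L_-G,G)>0 .
\end{equation}
Then $(\rho,Q)=-e_1$. Replacing the pair $R,\rho$ by $R+aQ,\rho-a\Lambda Q$ changes $(R,\rho)$ by $-2ae_1$, so we may assume $(R,\rho)=0$. The vectors
\[ (\varphi_1,\dots,\varphi_6)=(\Lambda Q,\ Q',\ -iQ,\ iR,\ iG,\ \rho) \]
span an $\cL$-invariant space $\cG$, and
\begin{equation}\label{eq:jordan}
 \cL\varphi_6=-\varphi_4,\quad\cL\varphi_4=\varphi_1,\quad\cL\varphi_1=-\varphi_3,\quad\cL\varphi_5=-\varphi_2,\quad\cL\varphi_2=\cL\varphi_3=0 .
\end{equation}
Let $\ell_1,\dots,\ell_6$ be the inner products with
\[ R/e_1,\quad-G/e_2,\quad i\rho/e_1,\quad i\Lambda Q/e_1,\quad-iQ'/e_2,\quad-Q/e_1, \]
in this order. Then $\ell_j(\varphi_k)=\delta_{jk}$. Thus $\Pi=1-\sum_j\varphi_j\ell_j$ is the projection along $\cG$ onto
\[ X=\{f\in L^2:(f,i\varphi)=0\text{ for all }\varphi\in\cG\}. \]
As in \cite{KLR}, we have the coercivity estimate
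\begin{equation}\label{eq:coerc}
 (Lf,f)\ge c\norm f_{H^{1/2}}^2-C\sum_{j\in\{1,2,3,6\}}\ell_j(f)^2 .
\end{equation}
Indeed, $L_+\ge0$ on $Q^\perp$ by \eqref{eq:sharpGN}. A null vector of this restricted form satisfies $L_+f\in\R Q$, so it is a combination of $\Lambda Q$ and $Q'$. Hence $(Lf,f)>0$ for nonzero $f$ annihilated by these four functionals, and \eqref{eq:coerc} follows from the compactness of $V\colon H^{1/2}\to L^2$.

The form $(L\cdot,\cdot)$ is therefore an equivalent inner product on $X^{1/2}=X\cap H^{1/2}$. Given $f\in X^{1/2}$, the Riesz theorem provides a unique $g\in X^{1/2}$ with $(Lg,\cdot)=(if,\cdot)$ on $X^{1/2}$. Both functionals vanish on $\cG$, so $\cL g=f$. Thus $\cL$ has a bounded inverse on $X^{1/2}$. By Lemma~\ref{lem:Y}, this inverse preserves $X\cap\cY$.

\section{An adiabatic invariant for the linearized flow}\label{sec:adiabatic}
Let $U(\sigma)=e^{\sigma\cL}$, a strongly continuous group on every $H^r$. It preserves the forms $(Lf,g)$ and $(if,g)$, and the spaces $\cG$ and $X$. By \eqref{eq:jordan} and \eqref{eq:coerc}, its norm on $H^{1/2}$ is $O(\jp\sigma^3)$. Since $U(\sigma)^*=-iU(-\sigma)i$, duality and interpolation give
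\begin{equation}\label{eq:poly}
 \norm{U(\sigma)}_{L^2\to L^2}\lesssim\jp\sigma^3 .
\end{equation}
We call a nonzero $f\in X\cap H^\infty$ a \emph{mode} of frequency $\omega>0$ if $\cL^2f=-\omega^2f$. In that case $U(\sigma)f=\cos(\omega\sigma)f+\omega^{-1}\sin(\omega\sigma)\cL f$. Let $X_p$ be the closed span of all modes in $L^2$. We assume nothing about its dimension.

\begin{lemma}[Virial theorem]\label{lem:virialthm}
If $g(\sigma)=U(\sigma)g_0$ stays in a compact subset of $H^1$, then $\Av_J([L,\Lambda]g,g)\to0$ as $J\to\infty$. Moreover, there is $\Omega\ge1$ such that every mode has frequency at most $\Omega$.
\end{lemma}
\begin{proof}
We have $\partial_\sigma(ig,D_\theta g)=([L,D_\theta]g,g)$, so the mean of the right side tends to zero for each $\theta$. As $\theta\to0$, we have $\theta^{-1}[L,D_\theta]g\to[L,\Lambda]g$ in $L^2$, uniformly on compact subsets of $H^1$. This proves the first claim.

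Now let $g_0$ be a mode, and let $|g|_r^2$ be the mean of $\norm{g(\sigma)}_{H^r}^2$ over a period. The first claim gives $|g|_{1/2}\lesssim|g|_0$. Also $\omega|g|_{-1/2}=|\cL g|_{-1/2}\lesssim|g|_{1/2}$. Hence $|g|_0^2\lesssim|g|_{1/2}|g|_{-1/2}\lesssim\omega^{-1}|g|_0^2$.
\end{proof}

\subsection{Construction of the invariant}
Fix a smooth odd function $h$ such that $h'=1$ on $[0,\Omega]$, $h'=0$ on $[2\Omega,\infty)$, and $h'$ is nonincreasing on $[0,\infty)$. Write $h'(\omega)=\int k(\sigma)e^{i\sigma\omega}d\sigma$, where $k$ is a real even Schwartz function. Then $h(\omega)=\int k(\sigma)\sigma^{-1}\sin(\sigma\omega)\,d\sigma$. We define
\begin{equation}\label{eq:Adef}
 A=h(|D|+1)+\int_\R\frac{k(\sigma)}\sigma\,i\big(U(\sigma)-e^{-i\sigma(|D|+1)}\big)\,d\sigma,\qquad\kappa=\frac1{2\Omega}.
\end{equation}

\begin{proposition}\label{prop:A}
The operator $A$ is bounded and symmetric on $L^2$, and it has the following properties.
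\begin{enumerate}
\item (Invariance) $U(\sigma)^*AU(\sigma)=A$.
\item (Coercivity) $(Af,f)\sim\norm f^2$ for $f\in X$.
\item (Bound states) $A=L$ on $\cG$ and on $X_p$. In particular, $\norm f_{H^1}\lesssim\norm f$ on $X_p$.
\item (Commutators) $[A,\partial_y]$ and $[A,\Lambda]$ are bounded, and
\begin{equation}\label{eq:Acomm}
 (1-\kappa)A-[A,\Lambda]=a(D)+\cK_0,
\end{equation}
where $a\ge0$ is a bounded symbol and $\cK_0$ is compact.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1.} We prove boundedness and (4). For $|\theta|\le1$, let $V^\theta=e^{-\theta}D_\theta^{-1}VD_\theta$. Let $U_\theta^0$ and $U_\theta$ be the groups generated by $-i(|D|+e^{-\theta})$ and $-i(|D|+e^{-\theta}-V^\theta)$. Then $U_\theta(\sigma)=D_\theta^{-1}U(e^{-\theta}\sigma)D_\theta$ satisfies \eqref{eq:poly}. A change of variable and Duhamel's formula give
\begin{gather*}
 D_\theta^{-1}AD_\theta=h(e^\theta|D|+1)+\cK(\theta),\\
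 \cK(\theta)=-\int_\R\frac{k(e^{-\theta}\sigma)}\sigma\int_0^\sigma U^0_\theta(\sigma-\tau)V^\theta U_\theta(\tau)\,d\tau\,d\sigma .
\end{gather*}
The generators depend on $\theta$ only through bounded operators that are $C^1$ in norm. By Duhamel's formula again, both groups are $C^1$ in $\theta$ in operator norm, with polynomial bounds in $\sigma$. So $\cK(\theta)$ is bounded and $C^1$ in norm.

Each $\cK(\theta)$ is compact. To see this, restrict the integral to $\delta<|\sigma|<1/\delta$, which changes it little in norm, and integrate first in $\sigma$. The result has the form $\int_{|\tau|<1/\delta}a_\tau(D)V^\theta U_\theta(\tau)\,d\tau$. The symbols $a_\tau$ are uniformly bounded and vanish at infinity by the Riemann--Lebesgue lemma. Each $a_\tau(D)V^\theta$ is thus compact, and by dominated convergence the integral maps weakly null sequences to strongly null ones.

It follows that $\cK'(0)$ is compact and $[A,\Lambda]=|D|h'(|D|+1)+\cK'(0)$. For $1\le\omega\le2\Omega$, concavity gives
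\[ (\omega-1)h'(\omega)\le(1-\kappa)\omega h'(\omega)\le(1-\kappa)h(\omega), \]
and the left side vanishes for $\omega>2\Omega$. This proves \eqref{eq:Acomm}. Conjugation by a translation changes only $V$, so the same differentiation shows that $[A,\partial_y]$ is bounded.

\smallskip\noindent\textbf{Step 2.} We prove (1) and (3). For $f\in H^1$, the identity $i\cL=L$ gives
\begin{equation}\label{eq:Aalt}
 Af=\int\frac{k(\sigma)}\sigma\,i(U(\sigma)f-f)\,d\sigma=L\int\frac{k(\sigma)}\sigma\int_0^\sigma U(\tau)f\,d\tau\,d\sigma .
\end{equation}
Since $U(\tau)^*L=LU(-\tau)$ and $k$ is even, $A$ is symmetric and satisfies (1). For $f\in\cG$, the function $U(\tau)f$ is a polynomial in $\tau$. Since $\int k=1$ and the higher moments of $k$ vanish, we get $Af=Lf$. For a mode, \eqref{eq:Aalt} gives $Af=\omega^{-1}h(\omega)Lf$, which equals $Lf$ by Lemma~\ref{lem:virialthm}. This extends to $X_p$ because $L$ is closed.

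\smallskip\noindent\textbf{Step 3.} We prove (2). On $X^{1/2}$ with the inner product $(L\cdot,\cdot)$, the generator $\cL$ is skew-adjoint with bounded inverse. Its spectrum therefore lies in $\{i\omega:|\omega|\ge\omega_0\}$ for some $\omega_0>0$. By \eqref{eq:Aalt}, the form $(A\cdot,\cdot)$ corresponds to the spectral multiplier $h(\omega)/\omega\gtrsim|\omega|^{-1}$. Hence, for $f,g\in X^{1/2}$,
\[ |(if,g)|=|(L\cL^{-1}f,g)|\lesssim(Af,f)^{1/2}(Ag,g)^{1/2}\lesssim(Af,f)^{1/2}\norm g . \]
Take $g=\Pi(if)$. Since $if$ is orthogonal to $\cG$, the left side is $\norm f^2$. Now (2) follows by density.
\end{proof}

By (3), we have $A\cG\subset i\cG$ and $(A\rho,\rho)=(R,\rho)=0$. Therefore, if $\ell_1(f)=\dots=\ell_5(f)=0$, then
\begin{equation}\label{eq:Afive}
 (Af,f)=(A\Pi f,\Pi f)\sim\norm{\Pi f}^2,\qquad|(Af,\varphi_j)|\lesssim|\ell_6(f)| .
\end{equation}

\subsection{Averaging over long intervals}
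We consider solutions $f\in C_\sigma L^2$ of
\begin{equation}\label{eq:pert}
 f_\sigma=\cL f+p_1\Lambda f+p_2\partial_yf+F,
\end{equation}
with $p_1,p_2$ continuous and $F\in C_\sigma L^2$. Let $B$ be a bounded symmetric operator such that $[B,\Lambda]$, $[B,\partial_y]$, and the form $(Bf,\cL f)$ are bounded on $L^2$. Then
\begin{equation}\label{eq:rule}
 \partial_\sigma(Bf,f)=2(Bf,\cL f)+p_1([B,\Lambda]f,f)+p_2([B,\partial_y]f,f)+2(Bf,F).
\end{equation}
Indeed, \eqref{eq:pert} is well-posed in $L^2$ and in $\{f\in H^1:\Lambda f\in L^2\}$, as one sees by undoing the dilation and the translation. So \eqref{eq:rule} follows by approximating the data and $F$. For $B=A$, the first term on the right vanishes.

The forms in \eqref{eq:intro} are defined by
\begin{align*}
 \bH(f)&=(1-\kappa)(Af,f)-([A,\Lambda]f,f)+2(Af,iV_1f),&V_1f&=2iQR\bar f,\\
 \bC(f)&=2(Af,i\cN^{(2)}(f)),&\cN^{(2)}(f)&=Q(2|f|^2+f^2).
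\end{align*}
Here $V_1=\partial_bV_{Q+ibR}|_{b=0}$ is symmetric, and $\cN^{(2)}$ is the gradient of $\int Q|f|^2\Re f$.

\begin{proposition}[Averaging]\label{prop:avg}
Let $J_n\to\infty$, and let $\delta_ne^{CJ_n}\to0$ for every $C$. Let $f_n$ be solutions of equations of the form \eqref{eq:pert} on $[0,J_n]$, uniformly bounded in $L^2$, with
\[ |p_1|+|p_2|+\norm F+\norm{(1-\Pi)f_n(0)}\le\delta_n . \]
Then, along a subsequence, $f_n=g+r_n$, where $g(\sigma)=U(\sigma)g_0$ with $g_0\in X_p$, the orbit of $g$ is precompact in $H^1$, and
\begin{gather}
 \Av_{J_n}\sup_{\phi\in\Sigma}(r_n,\phi)^2\to0\quad\text{for every compact }\Sigma\subset L^2,\label{eq:weak}\\
 \Av_{J_n}\norm{\jp y^{-1}r_n}^2\to0,\label{eq:local}\\
 \liminf_{n\to\infty}\Av_{J_n}\bH(f_n)\ge0 .\label{eq:Hpos}
\end{gather}
\end{proposition}
\begin{proof}
\textbf{Step 1.} We prove \eqref{eq:weak}. Equip $X$ with the inner product $\jp{f,g}_A=(Af,g)$. Then $U$ is an orthogonal group on $X$ with pure point subspace $X_p$. Orbits in $X_p$ are precompact in $L^2$, and hence in $H^1$. Pass to a subsequence along which $\Pi f_n(0)$ converges weakly, and let $g_0$ be the orthogonal projection of the limit onto $X_p$. The weak limit of $f_n^\circ=\Pi f_n(0)-g_0$ is then orthogonal to $X_p$.

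For $\phi\in\cY$ we have $\norm{U(\sigma)^*\phi}_{H^1}+\norm{\Lambda U(\sigma)^*\phi}\lesssim_\phi e^{C|\sigma|}$, since $[L,\Lambda]$ maps $H^1$ to $L^2$. Duhamel's formula and the assumption on $\delta_n$ give
\[ \sup_{0\le\sigma\le J_n}|(r_n(\sigma)-U(\sigma)f_n^\circ,\phi)|\to0 . \]
Write $(\cdot,\phi)=\jp{\cdot,\phi_p+\phi_c}_A$ on $X$, with $\phi_p\in X_p$ and $\phi_c\perp X_p$. Since the orbit of $\phi_p$ is precompact in $X_p$, we have $\jp{U(\sigma)f_n^\circ,\phi_p}_A\to0$ uniformly in $\sigma$. For $\phi_c$ we argue as in the RAGE theorem. Bounding an operator norm by the Hilbert--Schmidt norm,
\[
 \Av_J\jp{U(\sigma)f,\phi_c}_A^2\le\jp{f,f}_A\Big(\frac1{J^2}\int_0^J\!\!\int_0^J\jp{U(\sigma-\sigma')\phi_c,\phi_c}_A^2\,d\sigma\,d\sigma'\Big)^{1/2}.
\]
The last factor tends to zero by Wiener's theorem, because the spectral measure of $\phi_c$ has no atoms. Thus $\Av_{J_n}(r_n,\phi)^2\to0$. Approximating $\Sigma$ by finite subsets of $\cY$ gives \eqref{eq:weak}. In particular, $\Av_{J_n}\norm{\cK r_n}^2\to0$ for every compact operator $\cK$.

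\smallskip\noindent\textbf{Step 2.} We prove \eqref{eq:local} by a Morawetz estimate at the $L^2$ level. Let $P_\pm$ be the projections onto positive and negative frequencies, let $\psi=\arctan y$, and set $B=P_+\psi P_+-P_-\psi P_-$. Its commutators with $\Lambda$ and $\partial_y$ are bounded. Using $|D|P_\pm=\mp i\partial_yP_\pm$ and $\overline{Bf}=-B\bar f$, we compute
\[ 2(Bf,\cL f)=\sum_\pm\norm{\jp y^{-1}P_\pm f}^2+\big(i[B,Q^2](2f+\bar f),f\big). \]
For $a\in H^{1/2}$, the kernel of $[P_\pm,a]$ is a multiple of $(a(x)-a(y))/(x-y)$, which is square integrable. So $[B,Q^2]$ and $P_-\jp y^{-2}P_+$ are compact, and
\[ \mathbf m(f)\coloneqq2(Bf,\cL f)=\norm{\jp y^{-1}f}^2+(\cK_1f,f) \]
with $\cK_1$ compact. By \eqref{eq:rule}, the means of $\mathbf m(f_n)$ and $\mathbf m(g)$ tend to zero. So does the mean of the cross term between $g$ and $r_n$, by \eqref{eq:weak}. Hence $\Av_{J_n}\mathbf m(r_n)\to0$, and \eqref{eq:local} follows from Step 1.

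\smallskip\noindent\textbf{Step 3.} We prove \eqref{eq:Hpos}. Since $Ag=Lg$, we have $([A,D_\theta]g,g)=([L,D_\theta]g,g)$, and therefore $([A,\Lambda]g,g)=([L,\Lambda]g,g)$. Also $2(Lg,iV_1g)=2(g_\sigma,V_1g)$. Thus
\[ \bH(g)=(1-\kappa)(Ag,g)-([L,\Lambda]g,g)+\partial_\sigma(V_1g,g). \]
By Lemma~\ref{lem:virialthm}, the mean of $\bH(g)$ tends to $(1-\kappa)(Ag_0,g_0)\ge0$. The mean of the cross term in $\bH(g+r_n)$ tends to zero by \eqref{eq:weak}. Finally, \eqref{eq:Acomm} gives $\bH(r_n)\ge-C\norm{\cK_0r_n}-C\norm{\jp y^{-1}r_n}$, and the mean of the right side tends to zero.
\end{proof}

\section{Construction of the blow-up profile}
\subsection{Expansion to arbitrary order}
\begin{proposition}\label{prop:profile}
Let $N\ge2$. There are polynomials $Q_z\in\cY$, $q(z)\in\R^3$, and $Z(z)\in\R^2$ of degree at most $N$ in $z=(b,v)$ with the following properties.
\begin{enumerate}
\item $Q_z-Q-b\varphi_4-v\varphi_5$ is $O(|z|^2)$ and is annihilated by $\ell_1,\dots,\ell_5$.
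\item $q(z)=(-b,v,0)+O(|z|^2)$ and $Z(z)=O(|z|^2)$.
\item The polynomials $M(Q_z)-M(Q)$ and
\begin{equation}\label{eq:Psi}
 \Psi_z\coloneqq-i(E'(Q_z)+Q_z)+q\cdot\Gamma Q_z-Z\cdot\nabla_zQ_z
\end{equation}
contain only terms of degree at least $N+1$.
\end{enumerate}
The terms of $Q_z,q,Z$ of a given degree $n\le N$ do not depend on $N$.
\end{proposition}
\begin{proof}
By \eqref{eq:jordan}, the linear terms in (1) and (2) make both polynomials in (3) of size $O(|z|^2)$. Suppose they are $O(|z|^n)$ for some $n\ge2$, with homogeneous parts $M^{(n)}$ and $\Psi^{(n)}$ of degree $n$. Pairing \eqref{eq:Psi} with $Q_z$ gives
\[ (\Psi_z,Q_z)=-\tfrac12Z\cdot\nabla_zM(Q_z)=O(|z|^{n+1}). \]
Hence $\ell_6(\Psi^{(n)})=0$. Add homogeneous terms $g^{(n)}+a^{(n)}\rho$, $q^{(n)}$, $Z^{(n)}$ of degree $n$ to $Q_z$, $q$, $Z$, with $g^{(n)}\in X\cap\cY$. Up to higher-order terms, the mass changes by $-2e_1a^{(n)}$, and $\Psi_z$ changes by
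\[ \cL g^{(n)}-a^{(n)}\varphi_4+q^{(n)}\cdot(\varphi_1,\varphi_2,\varphi_3)-Z^{(n)}\cdot(\varphi_4,\varphi_5). \]
Choose $a^{(n)}=M^{(n)}/(2e_1)$ and $g^{(n)}=-\cL^{-1}\Pi\Psi^{(n)}$. Then choose $q^{(n)}$ and $Z^{(n)}$ to cancel the five remaining components.
\end{proof}

We abbreviate $L_z=|D|+1-V_{Q_z}$, $\cN_z=\cN_{Q_z}$, and
\[ (\varphi_1^z,\dots,\varphi_5^z)=(\Gamma Q_z,\nabla_zQ_z),\qquad\text{so that}\quad\varphi_j^z=\varphi_j+O(|z|). \]
Expanding $E+\frac12M$ and $P$ at $Q$, we find
\begin{equation}\label{eq:EP}
 E(Q_z)=\tfrac12(e_1b^2+e_2v^2)+O(|z|^3),\qquad P(Q_z)=2e_2v+O(|z|^2).
\end{equation}
Pairing \eqref{eq:Psi} with $E'(Q_z)$ and with $-2i\partial_yQ_z$ gives
\begin{equation}\label{eq:EPflow}
 Z\cdot\nabla_zI(Q_z)=q_1I(Q_z)+O(|z|^{N+1}),\qquad I\in\{E,P\}.
\end{equation}

\subsection{The approximate solution}\label{sec:W}
Fix $E_0>0$ and $P_0\in\R$, and let $\beta=(2E_0/e_1)^{1/2}$. By \eqref{eq:EP}, the system
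\begin{equation}\label{eq:IFT}
 \tau^{-2}E(Q_{\tau\zeta})=E_0,\qquad\tau^{-1}P(Q_{\tau\zeta})=\tau P_0
\end{equation}
is polynomial in $(\tau,\zeta)$ and has the nondegenerate solution $\zeta=(\beta,0)$ at $\tau=0$. The implicit function theorem gives a smooth curve $z_*(\tau)=(\beta\tau,0)+O(\tau^2)$ on which $E(Q_z)=\tau^2E_0$ and $P(Q_z)=\tau^2P_0$. For small $t<0$, define
\begin{equation}\label{eq:ODE}
 \frac{d\tau_*}{dt}=\frac{q_1}{2\tau_*},\qquad\frac{d\alpha_*}{dt}=q_2,\qquad\frac{d\gamma_*}{dt}=\frac{1+q_3}{\tau_*^2},\qquad\tau_*(0)=\alpha_*(0)=0,
\end{equation}
where $q=q(z_*(\tau_*))$ and $\gamma_*$ is any primitive. The right side of the first equation is smooth in $\tau_*$ and equals $-\beta/2$ at $\tau_*=0$. Thus
\begin{equation}\label{eq:lambdastar}
 \lambda_*\coloneqq\tau_*^2=\frac{E_0}{2e_1}t^2+O(|t|^3).
\end{equation}
The approximate solution is
\[ W^N_{E_0,P_0}(t,x)=\frac{e^{i\gamma_*}}{\lambda_*^{1/2}}\,Q_{z_*(\tau_*)}\Big(\frac{x-\alpha_*}{\lambda_*}\Big). \]
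In the time variable $ds=dt/\lambda_*$, the parameter $z=z_*(\tau_*)$ satisfies
\begin{equation}\label{eq:frame}
 s\sim|t|^{-1},\quad sz\to(2,0),\quad s^2\lambda_*E_0\to2e_1,\quad z_s=Z(z)+O(s^{-N}).
\end{equation}
For the last relation, differentiate $I(Q_z)=\lambda_*I_0$ for $I\in\{E,P\}$ and subtract \eqref{eq:EPflow}. This gives $\nabla_zI(Q_z)\cdot(z_s-Z)=O(s^{-N-1})$, and the two gradients are $(e_1\beta\tau_*,0)+O(\tau_*^2)$ and $(0,2e_2)+O(\tau_*)$.

\section{Modulation analysis}
Throughout this section, $u$ has mass $M(Q)$ and blows up as $t\uparrow0$. Constants may depend on $u$, and estimates are stated for times close to the blow-up time.

\begin{lemma}[Decomposition]\label{lem:dec}
There are $C^1$ parameters $(\lambda,\alpha,\gamma)$ such that the function $w=Q+\eta$ in \eqref{eq:renorm} satisfies $\ell_1(\eta)=\ell_2(\eta)=\ell_3(\eta)=0$, and $\lambda+\norm\eta_{H^{1/2}}\to0$ as $t\uparrow0$.
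\end{lemma}
The proof is recalled in Appendix~\ref{app:dec}. We set $z=(b,v)=(\ell_4(\eta),\ell_5(\eta))$. By \eqref{eq:w},
\begin{equation}\label{eq:eta}
 \eta_s=\cL\eta+i\cN_Q(\eta)+p\cdot\Gamma(Q+\eta).
\end{equation}
Conservation of mass gives $-2(Q,\eta)=\norm\eta^2$. Apply $\ell_1,\dots,\ell_4$ to \eqref{eq:eta}, and use \eqref{eq:jordan} and $\norm{\cN_Q(\eta)}_{L^1}\lesssim\norm\eta^2$. We obtain
\begin{equation}\label{eq:mod}
 |p-(-b,v,0)|+|b_s|+|\ell_6(\eta)|\lesssim\norm\eta^2 .
\end{equation}
Conservation of energy gives $\lambda E(u)=\frac12(L\eta,\eta)+O(\norm\eta_{H^{1/2}}^3)$, which is comparable to $\norm\eta_{H^{1/2}}^2$ by \eqref{eq:coerc}. If $E(u)=0$, then $\eta=0$ and $p=0$, contradicting $\lambda\to0$. So $E(u)>0$. Conservation of momentum reads $\lambda P(u)=2e_2v+P(\eta)$. Hence
\begin{equation}\label{eq:cons}
 \norm\eta_{H^{1/2}}^2+|v|\lesssim\lambda .
\end{equation}
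In particular $|(\lambda^{-1/2})_s|\lesssim1$. Therefore $s\to\infty$ as $t\uparrow0$, and
\begin{equation}\label{eq:lower}
 \lambda\gtrsim s^{-2},\qquad\int_s^\infty\lambda\,d\sigma=|t|\to0 .
\end{equation}

\subsection{The localized virial estimate}
\begin{proposition}\label{prop:virial}
Let $d=\norm\eta+\norm{\jp y^{-1}\eta}_{H^{1/2}}$. Then
\begin{equation}\label{eq:decay}
 b\ge-C\lambda,\qquad\lambda+|z|+\int_s^\infty d^2\,d\sigma\lesssim\frac1s .
\end{equation}
Consequently, for $s\ge s'$,
\begin{equation}\label{eq:dlog}
 \int_{s'}^s(d+\sigma d^2)\,d\sigma\lesssim1+\log(s/s').
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1.} Use the notation of Lemma~\ref{lem:comm} with $\chi=\jp y^{-1}$, and set
\[ \Phi=2(-i\Lambda Q,\eta)+(-i\Lambda_m\eta,\eta)=-2e_1b+O_m(\lambda). \]
We differentiate using \eqref{eq:eta} and the identities
\[ L\Lambda Q=-Q,\qquad\partial_y\Lambda=\Lambda\partial_y+\partial_y,\qquad2(\Lambda Q,\cN^{(2)}(\eta))=((V+yV')\eta,\eta). \]
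The result is
\begin{align*}
 \Phi_s={}&-2(Q,\eta)+([|D|,\Lambda_m]\eta,\eta)-(V\eta,\eta)\\
 &+((\psi_m-y)V'\eta,\eta)+2(\eta,i(\Lambda-\Lambda_m)\,p\cdot\Gamma Q)\\
 &+2p_2(\eta,iQ')+p_1(-i[\Lambda_m,\Lambda]\eta,\eta)+p_2(-i[\Lambda_m,\partial_y]\eta,\eta)\\
 &-2(\Lambda Q,|\eta|^2\eta)-2(\Lambda_m\eta,\cN_Q(\eta)).
\end{align*}
Since $\cN_Q$ is the gradient of $\int(Q|\eta|^2\Re\eta+\frac14|\eta|^4)$, an integration by parts removes the derivative from $\eta$ in the last term. Every term is then continuous on $H^{1/2}$. The identity holds for arbitrary $C^1$ parameters, so it is justified by approximating $u$ with smooth solutions.

The last line is $O_m(\lambda^{1/2}\norm\eta^2)$ by \eqref{eq:GN}. The commutators in the third line are first-order operators whose coefficients are bounded with all derivatives. By \eqref{eq:cons} and $|p|\lesssim\norm\eta$, that line is $O_m(\lambda\norm\eta)$. The second line is $o(1)\norm\eta^2$ as $m\to\infty$, because $Q\in\cY$. By Lemma~\ref{lem:comm} and conservation of mass, the first line equals
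\[ (L\chi_m\eta,\chi_m\eta)+\int(1-\chi_m^2)|\eta|^2+o(1)\norm\eta^2 . \]
We also have $\ell_j(\chi_m\eta)=\ell_j(\eta)+o(1)\norm\eta$. Apply \eqref{eq:coerc} and fix $m$ large. Then $\tilde b=-\Phi/(2e_1)$ satisfies
\begin{equation}\label{eq:riccati}
 \tilde b=b+O(\lambda),\qquad\tilde b_s\le-cd^2+C\lambda^2 .
\end{equation}

\smallskip\noindent\textbf{Step 2.} Since $\tilde b\to0$, integration gives
\begin{equation}\label{eq:intd}
 c\int_s^\infty d^2\,d\sigma\le\tilde b(s)+C\int_s^\infty\lambda^2\,d\sigma .
\end{equation}
Let $\bar\lambda(s)=\sup_{\sigma\ge s}\lambda(\sigma)$. By \eqref{eq:intd} and \eqref{eq:lower}, we have $b\ge-C\bar\lambda$. Hence $\lambda_s\le C\lambda\bar\lambda$ by \eqref{eq:mod}, and
\[ \bar\lambda(s)\le\lambda(s)+C\bar\lambda(s)\int_s^\infty\lambda\,d\sigma . \]
Thus $\bar\lambda\le2\lambda$ for large $s$. It follows that $b\ge-C\lambda$ and $s\lambda(s)\le4\int_{s/2}^s\lambda\lesssim1$.

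Now \eqref{eq:riccati} implies $\tilde b_s\le-c\tilde b^2+Cs^{-2}$. For large $C'$, the function $C'/s$ is a supersolution, so $\tilde b\le C'/s$. Together with \eqref{eq:cons} and \eqref{eq:intd}, this proves \eqref{eq:decay}. A dyadic decomposition and the Cauchy--Schwarz inequality give \eqref{eq:dlog}.
\end{proof}

\subsection{Vanishing of the radiation}
The next proposition is the main step of the proof. Note that $z$, $\lambda$, and $d$ do not depend on the order $N$ of the profile.

\begin{proposition}\label{prop:norad}
For every sufficiently large $N$, the function $\eps=w-Q_z$ satisfies $\norm{\eps(s)}\lesssim_Ns^{1-N}$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} We derive \eqref{eq:intro}. By Proposition~\ref{prop:profile}, $\ell_j(\eps)=0$ for $j\le5$. We have $\norm\eps\lesssim\norm\eta$ and $\norm\eps_{H^{1/2}}\lesssim\lambda^{1/2}$. For large $s$, we also have
\begin{equation}\label{eq:epsd}
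 |b|+\norm\eps+\norm{\jp y^{-1}\eps}_{H^{1/2}}\le Cd,
\end{equation}
with $C$ independent of $N$. By \eqref{eq:w} and \eqref{eq:Psi}, $\eps$ solves \eqref{eq:pert} with
\begin{gather*}
 F=-ip_3\eps+i(V_{Q_z}-V)\eps+i\cN_z(\eps)+\sum_{j\le5}\mu_j\varphi_j^z+\Psi_z,\\
 \mu=\big(p-q(z),\,Z(z)-z_s\big).
\end{gather*}
Expand $M(Q_z+\eps)=M(Q)$, and apply $\ell_1,\dots,\ell_5$ to the equation. This gives
\begin{equation}\label{eq:mu}
 |\ell_6(\eps)|+|\mu|\lesssim\norm\eta\norm\eps+s^{-N-1}.
\end{equation}

Set $\cA=(A\eps,\eps)$, and call a large time $s$ \emph{active} if $\cA(s)\ge s^{2-2N}$. By \eqref{eq:Afive} and \eqref{eq:mu}, it suffices to show that $s^{2N-2}\cA$ is bounded. At active times, $\cA\sim\norm\eps^2$ with constants independent of $N$, and $s^{-N-1}\lesssim\lambda\norm\eps$ by \eqref{eq:lower}. Hence \eqref{eq:GN}, \eqref{eq:Afive}, and \eqref{eq:mu} yield
\begin{equation}\label{eq:Fsmall}
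 |\ell_6(\eps)|+|\mu|+|(A\eps,\varphi_j^z)|+\norm F\lesssim\lambda^{1/2}\norm\eps .
\end{equation}
Moreover,
\begin{gather*}
 p=(-b,0,0)+O(\lambda),\qquad V_{Q_z}-V=bV_1+O(\lambda),\\
 \norm{\cN_z(\eps)-\cN^{(2)}(\eps)}\lesssim\lambda\norm\eps .
\end{gather*}
So \eqref{eq:rule} gives, at active times,
\begin{equation}\label{eq:As}
 \cA_s=-b([A,\Lambda]\eps,\eps)+2b(A\eps,iV_1\eps)+\bC(\eps)+O(\lambda\cA).
\end{equation}
Let $b_+=\max(b,0)$, so that $b=b_++O(\lambda)$ by \eqref{eq:decay}. Then $Y=\log(\cA/\lambda^{1-\kappa})$ satisfies
\begin{equation}\label{eq:Ys}
 Y_s=\frac{b_+\bH(\eps)+\bC(\eps)}{\cA}+O(\lambda).
\end{equation}

\smallskip\noindent\textbf{Step 2.} Suppose that $s^{2N-2}\cA$ is unbounded. We show that all large times are then active. Since $Q\lesssim\jp y^{-2}$, estimates \eqref{eq:GN} and \eqref{eq:epsd} give $|\bC(\eps)|\le Cd\norm\eps^2$. Hence $|(\log\cA)_s|\le Cd+C_N\lambda$ by \eqref{eq:As}. On any interval $[s',s]$ of active times, \eqref{eq:dlog} gives
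\[ \cA(s)\ge c\,\cA(s')(s'/s)^{C_1}, \]
where $C_1$ is independent of $N$ and $c>0$ is independent of $s,s'$. Take $2N-2\ge C_1$, and choose a large $s'$ with $c\,\cA(s')>2(s')^{2-2N}$. By continuity, every $s\ge s'$ is active.

\smallskip\noindent\textbf{Step 3.} Let $J=\log\log s$, $I_s=[s,s+J]$, and $\Delta_s=(J\int_{I_s}d^2)^{1/2}$. We claim that
\begin{equation}\label{eq:window}
 \liminf_{s\to\infty}\frac1{\Delta_s}\int_{I_s}\frac{b_+\bH(\eps)+\bC(\eps)}\cA\,d\sigma\ge0 .
\end{equation}
It is enough to prove this along a subsequence of any given sequence $s_n\to\infty$. Write $J_n,I_n,\Delta_n$ for the corresponding quantities, and note that $\int_{I_n}d\le\Delta_n$. Set
\[ \nu_n=\cA(s_n)^{1/2},\qquad f_n(\sigma)=\eps(s_n+\sigma)/\nu_n . \]
Since $d\lesssim\lambda^{1/2}\lesssim s^{-1/2}$, Step 2 gives $\cA=(1+o(1))\nu_n^2$ on $I_n$. In particular $\nu_n\lesssim d$ on $I_n$. By \eqref{eq:Fsmall}, Proposition~\ref{prop:avg} applies with $\delta_n=Cs_n^{-1/2}$. Let $f_n=g+r_n$ be the resulting decomposition.

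The integrand in \eqref{eq:window} is $O(d)$, so replacing $\cA$ by $\nu_n^2$ costs $o(\Delta_n)$. By \eqref{eq:mod}, $|b_s|\lesssim s^{-1/2}d$, so replacing $b_+$ by $b_+(s_n)$ costs $O(J_ns_n^{-1/2}\Delta_n)=o(\Delta_n)$. The same bound shows that $J_nb_+(s_n)\lesssim\Delta_n$. The integral therefore equals
\[ J_nb_+(s_n)\Av_{J_n}\bH(f_n)+\nu_n\int_0^{J_n}\bC(f_n)\,d\sigma+o(\Delta_n). \]
The first term is at least $-o(\Delta_n)$ by \eqref{eq:Hpos}.

For the second term, $Ag=Lg$ gives
\[ \bC(g)=2(g_\sigma,\cN^{(2)}(g))=2\partial_\sigma\int Q|g|^2\Re g . \]
Hence $\nu_n\int_0^{J_n}\bC(g)=O(\nu_n)=O(\Delta_n/J_n)$. Next, $|\cN^{(2)}(f_n)-\cN^{(2)}(g)|\lesssim\jp y^{-2}(|r_n|+|r_n|^2)$, because $g$ is bounded in $H^1$. By \eqref{eq:GN},
\[ |\bC(f_n)-\bC(g)|\lesssim|(r_n,Ai\cN^{(2)}(g))|+\norm{\jp y^{-1}r_n}\big(1+\norm{\jp y^{-1}r_n}_{H^{1/2}}\big). \]
By \eqref{eq:epsd}, we have $\nu_n(1+\norm{\jp y^{-1}r_n}_{H^{1/2}})\lesssim d$. The functions $Ai\cN^{(2)}(g(\sigma))$ lie in a compact subset of $L^2$. So the Cauchy--Schwarz inequality, \eqref{eq:weak}, and \eqref{eq:local} give
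\[ \nu_n\int_0^{J_n}|\bC(f_n)-\bC(g)|\,d\sigma=o(\Delta_n). \]
This proves \eqref{eq:window}.

\smallskip\noindent\textbf{Step 4.} We have $\Delta_s\lesssim\int_{I_s}(\sigma^{-1}+\sigma d^2)\,d\sigma$. Integrate \eqref{eq:Ys} over consecutive intervals $[s_j,s_{j+1}]=I_{s_j}$. By \eqref{eq:window}, \eqref{eq:dlog}, and $\int\lambda\,ds<\infty$, we obtain
\[ \liminf_{j\to\infty}\frac{Y(s_j)}{\log s_j}\ge0 . \]
On the other hand, $\cA\lesssim\lambda\lesssim1/s$ implies $Y\le-\kappa\log s+C$. This contradiction completes the proof.
\end{proof}

\subsection{Asymptotics of the parameters}
\begin{proposition}\label{prop:close}
There exist $E_*>0$ and $P_*\in\R$ with the following property. For every sufficiently large $N$, there are $x_0,\gamma_0\in\R$ such that
\[ \norm{u(t)-e^{i\gamma_0}W^N_{E_*,P_*}(t,\cdot-x_0)}\lesssim_N|t|^{N-4}. \]
\end{proposition}
\begin{proof}
Propositions~\ref{prop:virial} and~\ref{prop:norad} give $\norm\eta\lesssim1/s$. By \eqref{eq:mu},
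\[ p=q(z)+O(s^{-N}),\qquad z_s=Z(z)+O(s^{-N}). \]
By \eqref{eq:EPflow} and \eqref{eq:lower}, $(I(Q_z)/\lambda)_s=O(s^{2-N})$ for $I\in\{E,P\}$. So there are constants $E_*,P_*$ with
\begin{equation}\label{eq:limits}
 E(Q_z)/\lambda=E_*+O(s^{3-N}),\qquad P(Q_z)/\lambda=P_*+O(s^{3-N}).
\end{equation}
They do not depend on $N$, since changing $N$ changes $Q_z$ by $O(|z|^3)=o(\lambda)$. By \eqref{eq:EP}, $E_*\ge0$. If $E_*=0$, then $|z|^2\lesssim s^{3-N}$, so $(\log\lambda)_s=p_1$ is integrable. This contradicts $\lambda\to0$. Hence $E_*>0$.

We use the notation of Section~\ref{sec:W} for $(E_*,P_*)$, and set $\tau=\lambda^{1/2}$. Since $|v|\lesssim\lambda$ and $b\ge-C\lambda$, relations \eqref{eq:EP} and \eqref{eq:limits} give $z/\tau\to(\beta,0)$. Thus $\tau_t=p_1/(2\tau)\to-\beta/2$, and $\tau\sim|t|\sim1/s$. By \eqref{eq:limits}, $z/\tau$ solves \eqref{eq:IFT} up to $O(\tau^{N-3})$. Therefore $z=z_*(\tau)+O(\tau^{N-2})$, and
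\[ \tau_t=\frac{q_1(z_*(\tau))}{2\tau}+O(|t|^{N-3}). \]
Gronwall's inequality from $t=0$ gives $\tau-\tau_*=O(|t|^{N-2})$. Comparing $\alpha_t=p_2$ and $\gamma_t=(1+p_3)/\tau^2$ with \eqref{eq:ODE}, we find
\[ \alpha-\alpha_*=x_0+O(|t|^{N-1}),\qquad\gamma-\gamma_*=\gamma_0+O(|t|^{N-4}). \]
Together with Proposition~\ref{prop:norad}, this proves the claim.
\end{proof}

At this stage we do not know that $(E_*,P_*)=(E(u),P(u))$, because the error is small only in $L^2$.

\section{Backward estimate and uniqueness}
Fix $(E_0,P_0)$ and $N\ge12$. In this section we renormalize with the parameters of $W=W^N_{E_0,P_0}$, so that $z(s)$ satisfies \eqref{eq:frame}. Set $\cD=-\partial_s-iL_z+q(z)\cdot\Gamma$, and consider
\begin{equation}\label{eq:f}
 \cD f+i\cN_z(f)+F=0 .
\end{equation}
The function $Q_z+f$ is the renormalization of a solution of the half-wave equation exactly when \eqref{eq:f} holds with $F=\Psi_z+(Z-z_s)\cdot\nabla_zQ_z$. This forcing term is $O(s^{-N})$ in $L^2$.

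\begin{lemma}[Backward estimate]\label{lem:back}
For each $K\ge1$ there is $C_K\ge1$, independent of $N$, $E_0$, and $P_0$, with the following property. Let $s'$ be sufficiently large, depending on $K,N,E_0,P_0$. Suppose that $f\in C([s',s_1];H^{1/2})$ solves \eqref{eq:f} with $F\in C([s',s_1];L^2)$, and that
\begin{equation}\label{eq:boot}
 \norm f_{H^{1/2}}\le K/s,\qquad\norm f\le s^{-N/2}.
\end{equation}
Then, on $[s',s_1]$,
\[ \norm{f(s)}\lesssim s_1^{C_K}\norm{f(s_1)}+\int_s^{s_1}\sigma^{C_K}\norm{F(\sigma)}\,d\sigma . \]
\end{lemma}
\begin{proof}
For large $s$ we have $|z|\le3/s$, and the terms of degree at most two in the profile do not depend on $N$. For this reason the constants below depend only on $K$. Terms of size $O_N(s^{-N})$ are recorded as $O(s^{1-N})$.

Apply $\Lambda$, $\partial_y$, $-i$, and $\partial_{z_j}$ to \eqref{eq:Psi}. For $\Lambda$, use $\Lambda E'(Q_z)=E''(Q_z)\Lambda Q_z-E'(Q_z)$, and eliminate $E'(Q_z)$ by \eqref{eq:Psi}. Up to errors $O(s^{1-N})$ in $L^2$, we get
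\begin{align*}
 \cD\varphi_1^z&=-q_1\varphi_1^z-(1+q_3)\varphi_3^z+Z_1\varphi_4^z+Z_2\varphi_5^z,\\
 \cD\varphi_2^z&=-q_1\varphi_2^z,\qquad\cD\varphi_3^z=0,\\
 \cD\varphi_{3+j}^z&=-\partial_{z_j}q\cdot(\varphi_1^z,\varphi_2^z,\varphi_3^z)+\partial_{z_j}Z\cdot(\varphi_4^z,\varphi_5^z),\qquad j=1,2 .
\end{align*}
Write these relations as $\cD\varphi_j^z=\sum_k\mathsf M_{kj}\varphi_k^z+O(s^{1-N})$. With the weights
\[ (\omega_1,\dots,\omega_5)=(s^{-1},s^{-1},s^{-2},1,1), \]
they show that $\omega_k|\mathsf M_{kj}|\lesssim\omega_j/s$.

Decompose $f=\eps+\sum_{j\le5}c_j\varphi_j^z$ with $\ell_j(\eps)=0$ for $j\le5$. Let $c=(c_1,\dots,c_5)$, $c_6=(f,Q_z)$, and
\[ \mathsf y^2=(A\eps,\eps)+s^2c_6^2+\sum_{j\le5}\omega_j^2c_j^2,\qquad\Theta=\norm F+s^{-N/2}\norm f . \]
By Proposition~\ref{prop:profile}(3), $(\varphi_j^z,Q_z)=O(s^{1-N})$. Hence $|\ell_6(\eps)|\lesssim|c_6|+s^{1-N}|c|+\norm\eps/s$, and \eqref{eq:Afive} gives
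\[ \norm\eps+s|\ell_6(\eps)|\lesssim\mathsf y,\qquad s^{-2}\norm f\lesssim\mathsf y\lesssim s\norm f . \]
With $\mu=\mathsf Mc-c_s$, equation \eqref{eq:f} becomes
\[ \cD\eps+\sum_{j\le5}\mu_j\varphi_j^z+i\cN_z(f)=O_{L^2}(\Theta). \]
By \eqref{eq:GN} and \eqref{eq:boot}, we have $\norm{\cN_z(f)}_{L^1}\lesssim\norm f^2\le\Theta$ and
\[ \norm{\cN_z(f)}\lesssim\norm\eps\norm\eps_{H^{1/2}}+|c|^2\lesssim\mathsf y/s+\Theta . \]
Applying $\ell_1,\dots,\ell_5$ to the equation, we obtain $|\mu|\lesssim\mathsf y/s+\Theta$. Consequently
\[ |(\omega_jc_j)_s|\lesssim\mathsf y/s+\Theta,\qquad|(A\eps,\eps)_s|\lesssim\mathsf y(\mathsf y/s+\Theta), \]
where the second bound uses \eqref{eq:rule}. Finally, $L_z(iQ_z)=i(E'(Q_z)+Q_z)$ gives
\[ (c_6)_s=-(f,\Psi_z+(Z-z_s)\cdot\nabla_zQ_z)+(i\cN_z(f)+F,Q_z)=O(\Theta). \]
Altogether, $|(\mathsf y^2)_s|\lesssim\mathsf y(\mathsf y/s+s\Theta)\lesssim\mathsf y(\mathsf y/s+s\norm F)$. Gronwall's inequality finishes the proof.
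\end{proof}

The $H^{1/2}$ bound in \eqref{eq:boot} will come from the energy. If $\norm f$ and $|z|$ are small, expanding $E$ and using \eqref{eq:GN} gives
\begin{equation}\label{eq:energy}
 \norm f_{H^{1/2}}^2\le4|E(Q_z+f)-E(Q_z)|+C\norm f .
\end{equation}
We need a reference solution that is close to $W$ to high order in $H^{1/2}$. We construct it by the backward compactness argument of \cite{Merle90,RS,KLR}.

\begin{proposition}\label{prop:exist}
Let $N$ be sufficiently large. There is a solution $\cS^N_{E_0,P_0}$ with mass $M(Q)$, energy $E_0$, and momentum $P_0$ that blows up at $t=0$, and whose renormalization $Q_z+f_*$ satisfies, for large $s$,
\begin{equation}\label{eq:fstar}
 \norm{f_*}\le\tfrac12s^{-N/2},\qquad\norm{f_*}_{H^{1/2}}\lesssim s^{-N/4}.
\end{equation}
\end{proposition}
\begin{proof}
Let $t_n\uparrow0$, and let $u_n$ be the solution with $u_n(t_n)=W(t_n)$. Write its renormalization as $Q_z+f_n$. Since $E(W(t))=E_0$ for all $t$, we have $E(Q_z+f_n)=E(Q_z)$. Going backward from $t_n$, suppose that \eqref{eq:boot} holds with $K=1$. Then Lemma~\ref{lem:back} and \eqref{eq:energy} give
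\[ \norm{f_n}\lesssim_Ns^{C_K+1-N},\qquad\norm{f_n}_{H^{1/2}}^2\lesssim\norm{f_n}. \]
For large $N$ and $s$, this implies \eqref{eq:fstar} and strictly improves \eqref{eq:boot}. By continuity and the blow-up alternative, $u_n$ exists and satisfies these bounds on $[t_0,t_n]$, with $t_0<0$ independent of $n$.

On compact subintervals of $[t_0,0)$, the sequence $u_n$ is bounded in $H^{1/2}$ and $\partial_tu_n$ is bounded in $H^{-1/2}$. Along a subsequence, $u_n(t)$ converges for every $t$, weakly in $H^{1/2}$ and strongly in $L^6_{\rm loc}$. The limit is a solution in $L^\infty_{\rm loc}H^{1/2}$ that satisfies \eqref{eq:fstar}. By uniqueness in this class, it is continuous in $H^{1/2}$. Finally, the values of $M$, $E$, and $P$ at $Q_z+f_*$ and at $Q_z$ differ by $O(s^{-N/2})=o(\lambda_*)$. Letting $t\uparrow0$ identifies the conserved quantities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
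Let $u$ have mass $M(Q)$ and blow up at time $0$. Let $(E_*,P_*)$ be given by Proposition~\ref{prop:close}. We show that, for every sufficiently large $N$, the solution $u$ equals $\cS^N_{E_*,P_*}$ up to phase and translation.

After applying these symmetries, $\norm{u-W^N_{E_*,P_*}}\lesssim|t|^{N-4}$. Renormalize with the parameters of $W^N_{E_*,P_*}$, and write the renormalization of $u$ as $Q_z+f_*+f$. Then $\norm f\le s^{-N/2}$ for large $s$. By \eqref{eq:energy} and \eqref{eq:frame},
\[ \limsup_{s\to\infty}s^2\norm{f_*+f}_{H^{1/2}}^2\le8e_1\frac{|E(u)-E_*|}{E_*}. \]
So $f$ satisfies \eqref{eq:boot} with a constant $K$ independent of $N$. Take $N\ge4C_K+8$.

Subtracting the equations for $f_*+f$ and $f_*$, we see that $f$ solves \eqref{eq:f} with
\[ F=i\big(\cN_z(f_*+f)-\cN_z(f_*)-\cN_z(f)\big),\qquad|F|\lesssim|f_*|(1+|f_*|+|f|)|f| . \]
By \eqref{eq:log} and \eqref{eq:fstar}, $\norm F\lesssim s^{-N/4}\varpi(\norm f)$. Letting $s_1\to\infty$ in Lemma~\ref{lem:back}, we obtain
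\[ \norm{f(s)}\le\Xi(s)\coloneqq C\int_s^\infty\sigma^{-2}\varpi(\norm{f(\sigma)})\,d\sigma . \]
Thus $|\Xi'|\le Cs^{-2}\varpi(\Xi)$ for large $s$, and $\Xi(\infty)=0$. Since $\int_0^1dx/\varpi(x)=\infty$, it follows that $\Xi=0$ for large $s$. Hence $u=\cS^N_{E_*,P_*}$. In particular, $(E_*,P_*)=(E(u),P(u))$.

Define $\cS_{E_0,P_0}$ as the maximal extension of $\cS^N_{E_0,P_0}$ for one fixed admissible $N$. By what we have just proved, both $u$ and $\cS_{E(u),P(u)}$ agree with $\cS^{N'}_{E(u),P(u)}$ up to phase and translation, for all large $N'$. This proves \eqref{eq:class}. The rate \eqref{eq:rate} follows from \eqref{eq:lambdastar}, \eqref{eq:fstar}, and $\norm Q_{\dot H^{1/2}}^2=M(Q)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:past}]
Suppose that the maximal interval $(T_-,T_+)$ of $u$ is bounded. By the preceding proof and time reversal, $u$ is described by \eqref{eq:fstar} near both endpoints, up to symmetries. In particular, $|u|^2\rightharpoonup M(Q)\delta_{x_\pm}$ as $t\to T_\pm$ for some points $x_\pm$.

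First take $\chi=\jp y^{-1}$ in the notation of Lemma~\ref{lem:comm}. The Fourier transform of $\chi_m^2$ is positive, so \eqref{eq:calderon} gives $|\frac d{dt}\int\psi_m|u|^2|\le M(Q)$. Integrating and letting $m\to\infty$, we get $|x_+-x_-|\le T_+-T_-$.

Next take $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and let $m>|x_\pm|+1$. By Lemma~\ref{lem:comm}, the function $\Phi_m=(-i\Lambda_mu,u)$ satisfies
\[ \frac{d\Phi_m}{dt}=2E(\chi_mu)-\frac12\int\chi_m^2(1-\chi_m^2)|u|^4+O(1/m). \]
For each $t$, this tends to $2E(u)$ as $m\to\infty$. It is also bounded below uniformly in $t$ and $m$. Indeed, $E(\chi_mu)\ge0$ by \eqref{eq:sharpGN}, and $\int_{|x|\ge m}|u|^4\lesssim1$ by \eqref{eq:fstar} and the bound $|Q_z|^2\lesssim\jp y^{-1}$, which holds for all functions in $\cY$. Furthermore, \eqref{eq:fstar} and $\int|y||\Im(\overline{Q_z}\partial_yQ_z)|\lesssim|z|$ show that $\Phi_m\to x_\pm P(u)$ as $t\to T_\pm$. Fatou's lemma now gives
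\[ 2E(u)(T_+-T_-)\le(x_+-x_-)P(u)\le|P(u)|(T_+-T_-), \]
contrary to the assumption.
\end{proof}

\appendix
\section{Decomposition}\label{app:dec}
\begin{proof}[Proof of Lemma~\ref{lem:dec}]
Let $\lambda_0(t)=\norm Q_{\dot H^{1/2}}^2/\norm{u(t)}_{\dot H^{1/2}}^2$, which tends to zero. The functions $\lambda_0^{1/2}u(t,\lambda_0\,\cdot)$ have the same $L^2$ and $\dot H^{1/2}$ norms as $Q$, and their energy $\lambda_0E(u)$ tends to zero. They are therefore extremizing for the Gagliardo--Nirenberg inequality. Extremizing sequences with this normalization converge to $Q$ in $H^{1/2}$ up to phase and translation, by concentration-compactness and \cite{FL}; see \cite[Section~2]{KLR}.

For $w$ near $Q$, consider the map
\[ (\lambda,\alpha,\gamma)\mapsto\Big(\ell_j\big(e^{-i\gamma}\lambda^{1/2}w(\lambda\,\cdot+\alpha)-Q\big)\Big)_{j=1,2,3}. \]
At $w=Q$ and $(\lambda,\alpha,\gamma)=(1,0,0)$, its Jacobian is $(\ell_j(\varphi_k))_{j,k\le3}$, the identity matrix. The implicit function theorem gives locally unique parameters, with $\gamma$ defined modulo $2\pi$, such that the orthogonality conditions hold, $\lambda/\lambda_0\to1$, and $\norm\eta_{H^{1/2}}\to0$. We lift $\gamma$ continuously. The parameters are $C^1$ because $u\in C^1_tH^{-1/2}$ and the vectors defining the $\ell_j$ belong to $\cY$.
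\end{proof}

\end{document}
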